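\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{microtype}
\usepackage[margin = 1.28in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\eps}{\varepsilon}

\title{Triangles are not uniformly Ramsey,\\ and the weak Knaster conjecture is false}
\author{Claude}
\date{Autonomous unpublished manuscript}

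\begin{document}

\maketitle

\begin{abstract}
Frankl and R\"odl proved that every triangle appears monochromatically in every $r$-colouring of $\RR^n$, once $n$ is large in terms of $r$ and the triangle. We show that the dependence on the triangle cannot be removed: in every dimension, some triangle can be avoided with ten colours, and some simplex on $43$ vertices with two. The same construction disproves the weak Knaster conjecture. On every sphere $S^{n-1}$ we find a smooth real function and four points, no rotation of which lies in a level set of the function. It follows that the cases of Knaster's problem settled by Hopf and by Floyd are the only ones that hold in a dimension independent of the configuration.
\end{abstract}

\section{Introduction}

For a finite Euclidean set $X$, let $n_r(X)$ be the least $n$ for which every $r$-colouring of $\RR^n$ has a colour class containing a congruent copy of $X$. Following Erd\H{o}s, Graham, Montgomery, Rothschild, Spencer and Straus \cite{EGMRSS}, we call $X$ \emph{Ramsey} if $n_r(X)$ is finite for all $r$. They showed that a Ramsey set must lie on a sphere. Frankl and R\"odl showed that all triangles \cite{FR86}, and later all simplices \cite{FR90}, are Ramsey. (Triangles and simplices are nondegenerate throughout.)

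Much has been learned this year about when $n_r(X)$ is finite. Answering a question of Ivan, Leader and Walters \cite{ILW}, Moore \cite{Moore} proved that a Ramsey set stays Ramsey when a point outside its affine hull is added; see also \cite{Mirabi}. P\'alv\"olgyi \cite{Palvolgyi} found a spherical set that is not Ramsey, and a preprint of OpenAI \cite{OpenAI} classifies the Ramsey sets by an algebraic criterion.

These results treat one configuration at a time. They leave open whether a single dimension, depending only on the number of colours and the number of vertices, serves for all simplices. For triangles and two colours it does, since $n_2(T)\leq 3$ for every triangle $T$ \cite{EGMRSS}. We show that this fails with more colours, and we determine the families of triangles for which it fails.

\begin{theorem}\label{thm:triangles}
For every $n$ there is a $\delta>0$ such that each triangle $T$ with an angle of at least $\pi-\delta$ satisfies $n_{50}(T)>n$, and satisfies $n_{10}(T)>n$ if it is isosceles. Conversely, for every $r$ and $\delta>0$, the function $n_r$ is bounded on the triangles whose angles are at most $\pi-\delta$.
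\end{theorem}

The dimension blows up in the same way near every non-spherical set. Call $y_1,\dots,y_m$ a \emph{$\delta$-copy} of $X=\{x_1,\dots,x_m\}$ if $\|y_j-y_k\|$ and $\|x_j-x_k\|$ differ by at most $\delta$ for all $j,k$.

\begin{theorem}\label{thm:general}
Let $X$ be a non-spherical set of $m$ points, and let $r=2(2m-1)^{m-1}$. For every $n$ there are a $\delta>0$ and an $r$-colouring of $\RR^n$ with no monochromatic $\delta$-copy of $X$. If $X$ consists of $43$ equally spaced collinear points, the same holds with $r=2$.
\end{theorem}

In particular, $n_2$ is unbounded on the simplices with $43$ vertices. Moore's theorem cannot be made uniform in the apex either. Fix a Ramsey base $B$ and a point $u$ of its affine hull that is not on its circumsphere. Then, for an $r$ depending only on $|B|$, we have $n_r(B\cup\{z\})\to\infty$ as the apex $z$ tends to $u$.

For $\delta=0$, the first part of Theorem~\ref{thm:general} is essentially the theorem of Erd\H{o}s et al., whose colouring is a function of $\|x\|^2$. That colouring does not survive perturbation, as a sphere of large radius about the origin is monochromatic and contains very flat triangles. One can cut space into bounded pieces and colour each piece about its own centre, giving adjacent pieces disjoint palettes. By Lebesgue's covering theorem, however, this takes $n+1$ palettes. Our construction needs only two.

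The construction also settles a continuous counterpart of the question. In 1947 Knaster \cite{Knaster} asked whether, given $m$ points of the unit sphere $S^{n-1}$ and a continuous map $S^{n-1}\to\RR^d$ with $n=m+d-1$, the points can be rotated so that they all have the same image. This is true for $m=2$ by a theorem of Hopf \cite{Hopf}, and for $(m,d)=(3,1)$ by a theorem of Floyd \cite{Floyd}. It is false in general: see \cite{BB,Chen} for vector-valued maps, and Kashin and Szarek \cite{KS} and Hinrichs and Richter \cite{HR} for real-valued ones. Those counterexamples show that Knaster's value of $n$ is too small. They do not exclude the following statement, for which see \cite{DK,BK}.

\begin{conjecture}[Weak Knaster conjecture]\label{conj:knaster}
For all $m$ and $d$ there is an $n\geq 2$ such that, for every $m$-point set $X\subseteq S^{n-1}$ and every continuous map $f:S^{n-1}\to\RR^d$, there is a $\rho\in O(n)$ for which $f$ is constant on $\rho X$.
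\end{conjecture}

Interest in the real-valued case, and especially in norms, comes from Milman's observation \cite{Milman} that Knaster's problem is linked to Dvoretzky's theorem. To our knowledge, the conjecture was open already for $(m,d)=(4,1)$. Its resemblance to Euclidean Ramsey theory was pointed out by Bukh and Karasev \cite{BK}, who used ideas from that theory to find a suitable $n$ for each fixed triangle not lying on a great circle. We prove

\begin{theorem}\label{thm:knaster}
Let $n\geq2$. In each of the following cases there are a set $X$ on a great circle of $S^{n-1}$ and a smooth map $f$ on $S^{n-1}$ such that $f$ is non-constant on $\rho X$ for every $\rho\in O(n)$:
\begin{enumerate}[label=\textup{(\alph*)},itemsep=0pt]
\item $|X|=4$ and $f$ is real-valued;
\item $|X|=3$ and $f$ takes values in $\RR^2$;
\item $|X|=7$ and $f$ is the restriction of a norm on $\RR^n$.
\end{enumerate}
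Consequently, Conjecture~\ref{conj:knaster} holds for the pair $(m,d)$ if and only if $m\leq 2$ or $(m,d)=(3,1)$.
\end{theorem}

The sets $X$ in Theorem~\ref{thm:knaster} depend on $n$, so we do not decide the variant in which $X$ is fixed before $n$ is chosen. We have not tried to optimise the numbers $7$, $10$, $43$ and $50$, or to estimate $\delta$ in terms of $n$.

All three theorems rest on one geometric fact: a sphere or flat torus of any dimension is covered by two open sets, each of which carries a strictly convex function. The proofs use only calculus, compactness and Ramsey's theorem, apart from the positive cases in Theorem~\ref{thm:knaster}, which are the theorems of Hopf and Floyd. We begin with Theorem~\ref{thm:knaster}, since it needs the simplest form of the construction.

\section{Preliminaries}

Throughout, $M$ is the round sphere $S^{n-1}$, the projective space $S^{n-1}/\{\pm1\}$, or the flat torus $\TT^n=\RR^n/\ZZ^n$. We identify functions on the last two with even functions on $S^{n-1}$ and with periodic functions on $\RR^n$, and likewise for subsets. Let $v$ be a unit tangent vector to $M$, and let $\gamma$ be the geodesic with $\gamma'(0)=v$. For a smooth function $g$ we write
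$$
D^jg(v)=(g\circ\gamma)^{(j)}(0),
$$
so that $D^2g$ is the quadratic form of the Hessian. We write $A\preceq B$ if $B-A$ is positive semidefinite.

We say that $g$ is \emph{convex at} $x$ if $\Hess g(x)$ is positive definite, and \emph{convex on} $Z$ if it is convex at every point of $Z$. This refers to all directions in $M$, however thin $Z$ may be. The set on which $g$ is convex is open, and on a geodesic segment inside it $g$ takes no value three times.

A \emph{small ball} is an open ball of radius $1/4$ in $M$. If its centre is $c$, then $\dist(c,\cdot)^2$ is smooth and convex on a neighbourhood of its closure. Indeed, the Hessian is $2I$ on the torus. In the other two cases each of its eigenvalues at distance $t$ from $c$ is $2$ or $2t\cot t$.

We need the following description of non-spherical sets.

\begin{lemma}[\cite{EGMRSS}]\label{lem:weights}
If $\{x_1,\dots,x_m\}$ is not spherical, then there are reals $\lambda_1,\dots,\lambda_m$ with
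$$
\sum_j\lambda_j=0,\qquad \sum_j\lambda_jx_j=0,\qquad \sum_j\lambda_j\|x_j\|^2=2.
$$
\end{lemma}

\begin{proof}
Otherwise, by linear duality, $\|x\|^2$ agrees on the set with an affine function. Completing the square then places the set on a sphere.
\end{proof}

An \emph{$s$-chain} is a finite sequence in $\RR^n$ whose consecutive terms are at distance at most $s$. A set $K\subseteq\RR^n$ is \emph{$(D,s)$-scattered} if every $s$-chain in $K$ has diameter at most $D$. It is \emph{scattered} if this holds for some $D,s>0$. The next lemma is the usual union argument from the theory of asymptotic dimension; compare \cite{BD}.

\begin{lemma}\label{lem:union}
If $K$ is $(D,s)$-scattered, $K'$ is $(D',s')$-scattered and $D'+2s'\leq s$, then $K\cup K'$ is $(D+2s,s')$-scattered.
\end{lemma}

\begin{proof}
Take an $s'$-chain in $K\cup K'$. Each run of consecutive terms outside $K$ has diameter at most $D'$, so we may assume that some term lies in $K$. The terms in $K$ form an $s$-chain, and so have diameter at most $D$. Every other term is within $s$ of one of them.
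\end{proof}

\section{Proof of Theorem~\ref{thm:knaster}}\label{sec:knaster}

The idea is as follows. No function is convex on all of $M$, because it must attain a maximum. Cover $M$ by finitely many small balls, and think of their boundaries as a wall that cuts $M$ into small rooms. Each room carries a convex function. The main point is that the whole wall carries one too. A geodesic that touches the boundary of a ball bends away from it, so a function that increases steeply across this boundary is convex along that geodesic. We apply this first where the most boundaries meet, and then work outwards.

The wall and the rooms give the two coordinates of the map in (b). For (a) we use only the wall, and add an antipodal point whose role is to force the other three points to lie close to it.

The next two statements are real analogues of standard arguments for plurisubharmonic functions; compare Sibony's work on $B$-regular sets \cite{Sibony}.

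\begin{lemma}\label{lem:local}
Let $Z\subseteq M$ be compact and let $x\in Z$. Suppose that on some open neighbourhood $V$ of $x$ there is a smooth convex function $h$ that vanishes on $Z\cap V$. Then there is a smooth function $G$ on $M$ that is convex at $x$ and satisfies $\Hess G\succeq0$ on $Z$.
\end{lemma}

\begin{proof}
Choose smooth functions $\varphi,\psi\geq0$ with compact support in $V$, such that $\varphi(x)=1$ and $\psi=1$ on $\supp\varphi$. Choose $c,L>0$ so that $D^2h\geq 2c$ and $|D\varphi|\leq L$ for all unit vectors based in $\supp\varphi$. Put
$$
G=\varphi^2h+\frac{2L^2}{c}\,\psi h^2,
$$
extended by zero outside $V$. At a point of $Z\cap V$ we have $h=0$, and so
$$
D^2G=\varphi^2D^2h+4\varphi\,D\varphi\,Dh+\frac{4L^2}{c}\,\psi\,(Dh)^2\geq c\varphi^2,
$$
where we used $4L\varphi|Dh|\leq c\varphi^2+4L^2(Dh)^2/c$ on $\supp\varphi$. Near every point outside $V$, the function $G$ is zero.
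\end{proof}

\begin{proposition}\label{prop:wall}
Let $\Sigma\subseteq M$ be the union of the boundaries of finitely many small balls. Then some smooth function on $M$ is convex on $\Sigma$.
\end{proposition}

\begin{proof}
Let the boundaries be $S_1,\dots,S_q$, and let $Z_j$ be the compact set of points that lie on at least $j$ of them. Thus $Z_{q+1}=\emptyset$ and $Z_1=\Sigma$. We find a function that is convex on $Z_j$ by downward induction on $j$.

Let $j\geq1$ and suppose that $g$ is convex on $Z_{j+1}$. Let $Y$ be the compact set of points of $Z_j$ at which $g$ is not convex. A point $x\in Y$ lies on exactly $j$ of the boundaries, and a small neighbourhood $V$ of $x$ misses all the others. Hence $Z_j\cap V$ is contained in every boundary through $x$. If $c$ is the centre of one of the corresponding balls, then Lemma~\ref{lem:local} applies to $Z_j$ and $x$, with $h=\dist(c,\cdot)^2-1/16$.

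Since $Y$ is compact, a finite sum $G$ of the resulting functions is convex on $Y$ and satisfies $\Hess G\succeq0$ on $Z_j$. The sets
$$
\{x\in Z_j: g+tG\text{ is convex at }x\},\qquad t>0,
$$
are open in $Z_j$, increase with $t$, and cover $Z_j$. By compactness, one of them is all of $Z_j$.
\end{proof}

\begin{corollary}\label{cor:two}
There are smooth functions $g_1,g_2$ on $M$ and an open cover $M=U_1\cup U_2$ such that $g_i$ is convex on $U_i$.
\end{corollary}

\begin{proof}
Cover $M$ by small balls $B_1,\dots,B_q$ with centres $c_1,\dots,c_q$, and let $\Sigma$ be the union of their boundaries. Take $g_1$ from Proposition~\ref{prop:wall}, and let $U_1\supseteq\Sigma$ be the set on which it is convex. For $x\notin\Sigma$, let $j(x)$ be the least $j$ with $x\in B_j$. This index is locally constant, so $\dist(c_{j(x)},x)^2$ is smooth and convex on $M\setminus\Sigma$. To obtain $g_2$, multiply it by a smooth function that is $0$ near $\Sigma$ and is $1$ on an open neighbourhood $U_2$ of $M\setminus U_1$.
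\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:knaster}\textup{(a)}]
Choose small balls $B_1,\dots,B_q$ such that the balls $\pm B_j$ cover $S^{n-1}$, and let $\Sigma=-\Sigma$ be the union of their boundaries. Let $g$ be convex on $\Sigma$. Replacing $g(x)$ by $g(x)+g(-x)$, we may assume that $g$ is even.

For $x\notin\Sigma$, take the least $j$ with $x\in B_j\cup(-B_j)$, and set $\sigma(x)=1$ if $x\in B_j$ and $\sigma(x)=-1$ if $x\in-B_j$. Set $\sigma=0$ on $\Sigma$. Then $\sigma$ is odd, and it is locally constant off $\Sigma$. Let $\chi$ be a smooth even function that is $0$ near $\Sigma$ and is $1$ wherever $g$ is not convex. Define the smooth function
$$
f=g+\eps\chi\sigma.
$$
The set $Z=\{\chi=0\}$ is compact and $g$ is convex on it. So for small $\eps>0$ the function $f$ is convex on $Z$, and hence at all points within some distance $\theta\in(0,\pi/2)$ of $Z$.

Let $X$ consist of the points with angular coordinates $-\theta,0,\theta,\pi$ on a great circle. Suppose that $f$ is constant on $\rho X$, and call its points $x,y,z,-y$, in this order. Then
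$$
0=f(y)-f(-y)=2\eps\chi(y)\sigma(y),
$$
so $y\in Z$. Therefore $f$ is convex on the arc from $x$ through $y$ to $z$. But it takes one value three times on this arc, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:knaster}\textup{(b)}]
Apply Corollary~\ref{cor:two} to $S^{n-1}$ and put $f=(g_1,g_2)$. By the Lebesgue number lemma, every sufficiently short arc of a great circle lies in $U_1$ or in $U_2$. Any three points on such an arc will serve as $X$.
\end{proof}

The antipodal point is of no use for even functions. For (c) we instead merge the two convex functions into one by a rapid oscillation. We will use this again for two-colourings in Section~\ref{sec:general}.

\begin{lemma}\label{lem:oscillate}
Let $\eta$, $g$ and $\kappa\geq0$ be smooth functions on $M$, with $g$ convex on $\supp\kappa$ and $\eta$ convex on $\{\kappa=0\}$. Then there are $N,\ell>0$ such that
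$$
f=\eta+\kappa^3\sin(Ng)
$$
has the following property. Along any geodesic segment of length at most $\ell$, at least one of the derivatives of $f$ of orders $2,\dots,6$ has no zero.
\end{lemma}

\begin{proof}
It suffices to find $N$ such that $D^2f,\dots,D^6f$ have no common zero. Indeed, $\max_{2\leq j\leq6}|D^jf|$ is then bounded away from zero on the compact set of unit tangent vectors, while $D^3f,\dots,D^7f$ are bounded.

Suppose instead that for each positive integer $N$ there is a common zero $v_N$, based at $x_N$ and tangent to the geodesic $\gamma_N$. Write $k=\kappa(x_N)$. If $k=0$ then $D^2f(v_N)=D^2\eta(v_N)>0$, so $k>0$. Put
$$
\phi(t)=Ng(\gamma_N(t)),\qquad \tau=\max\bigl\{|\phi'(0)|,\ \phi''(0)^{1/2}\bigr\}.
$$
As $g$ is convex on $\supp\kappa$, we have $\tau\geq c\sqrt N$ for a constant $c>0$. Moreover,
$$
0=D^2f(v_N)=D^2\eta(v_N)+O(k^3\tau^2+k^2\tau+k).
$$
If $k^3\tau^2\to0$ along a subsequence, then along it $k\to0$ and the whole error term tends to $0$. This is impossible, since $\eta$ is convex on $\{\kappa=0\}$. Hence $k^3\tau^2$ is bounded away from zero, and so $k\tau\to\infty$.

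Now consider the derivatives at $s=0$ of
$$
\frac{f(\gamma_N(s/\tau))}{k^3}=\frac{\eta(\gamma_N(s/\tau))}{k^3}+\left(\frac{\kappa(\gamma_N(s/\tau))}{k}\right)^3\sin\phi(s/\tau).
$$
For $j\geq3$, the $j$th derivative of the first term on the right is $O(k^{-3}\tau^{-j})=o(1)$. The function in large brackets has value $1$, and its $j$th derivative is $O(k^{-1}\tau^{-j})=o(1)$ for $j\geq1$. The $j$th derivative of $\phi(s/\tau)$ is $O(N\tau^{-j})=o(1)$ for $j\geq3$. Pass to a subsequence on which $\phi(0)\to\omega$ modulo $2\pi$, $\phi'(0)/\tau\to\alpha$ and $\phi''(0)/\tau^2\to\beta$. Then $\max\{|\alpha|,\beta\}=1$, and the derivatives of orders $3,\dots,6$ of
$$
w(s)=\sin(\omega+\alpha s+\beta s^2/2)
$$
all vanish at $0$. However,
\begin{align*}
w^{(3)}(0)&=-\alpha^3\cos\omega-3\alpha\beta\sin\omega,\\
w^{(4)}(0)&=-6\alpha^2\beta\cos\omega+(\alpha^4-3\beta^2)\sin\omega.
\end{align*}
This linear system in $(\cos\omega,\sin\omega)$ has determinant $-\alpha^3(\alpha^4+15\beta^2)$, so we must have $\alpha=0$ and $\beta=1$. Then $w^{(4)}(0)=-3\sin\omega$ and $w^{(6)}(0)=-15\cos\omega$, and these cannot both vanish.
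\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:knaster}\textup{(c)}]
Apply Corollary~\ref{cor:two} to projective space, and choose a smooth $\kappa\geq0$ that is supported in $U_1$ and equals $1$ outside $U_2$. Lemma~\ref{lem:oscillate}, with $g=g_1$ and $\eta=g_2$, gives an even function $f_0$ on $S^{n-1}$ and a length $\ell$. By Rolle's theorem, $f_0$ takes no value seven times on a great-circle arc of length at most $\ell$. Let $X$ be any seven points on such an arc. For small $\eps>0$, the even homogeneous function
$$
p(x)=\|x\|^2\bigl(1+\eps f_0(x/\|x\|)\bigr)
$$
is positive and has positive definite Hessian on $\RR^n\setminus\{0\}$. So $\sqrt p$ is a norm, and on $S^{n-1}$ it has the same level sets as $f_0$.
\end{proof}

A counterexample remains one if we add points to $X$ or coordinates to $f$. Thus (a) and (b) refute Conjecture~\ref{conj:knaster} whenever $m\geq4$, or $m=3$ and $d\geq2$. The case $m=1$ is trivial, and the remaining cases are those of Hopf and Floyd. This proves the last assertion of Theorem~\ref{thm:knaster}.

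\section{Proof of Theorem~\ref{thm:triangles}}\label{sec:triangles}

We would like to colour by the values of $g_1$ and $g_2$ modulo a constant, as Erd\H{o}s et al.\ do with $\|x\|^2$. Convexity alone is not enough for this. The number of colours would depend on the ratio between the extreme eigenvalues of the Hessian, which may grow with $n$. We therefore correct the Hessian until it is almost the identity. Each correction adds small, linearly distorted copies of the function in Proposition~\ref{prop:wall}, and removes a fixed proportion of the error at the cost of thinning the wall. The scheme is modelled on Nash's iteration for $C^1$ isometric embeddings \cite{Nash}.

\begin{proposition}\label{prop:pinch}
For every $n$ and $\eps>0$ there are smooth functions $g_1,g_2$ on $\TT^n$ such that the two open sets
$$
U_i=\{x:\|\Hess g_i(x)-I\|<\eps\}
$$
cover $\TT^n$. Here the norm is the operator norm.
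\end{proposition}

\begin{proof}
\emph{Step 1: the building block.} Cover $\TT^n$ by finitely many small balls, and let $\Sigma\subseteq\RR^n$ be the periodic union of their boundaries. Proposition~\ref{prop:wall} gives a smooth periodic function $G$ that is convex on $\Sigma$, and so on the closed $t$-neighbourhood of $\Sigma$ for some $t>0$. Let $K_0=\{x:\dist(x,\Sigma)\geq t\}$. After multiplying $G$ by a constant, we have
\begin{equation}\label{eq:block}
cI\preceq\Hess G\preceq I\qquad\text{outside }K_0,
\end{equation}
for some $c\in(0,1]$. The segments joining consecutive terms of a $(t/2)$-chain in $K_0$ miss $\Sigma$, so the chain stays in one ball. Hence $K_0$ is scattered. We keep $G$, $K_0$ and $c$ fixed from now on.

\medskip
\emph{Step 2: the correction.} Call $a>0$ \emph{attainable} if there are a smooth periodic function $g$, a closed periodic scattered set $K$ and a number $b>0$ such that the error $E=I-\Hess g$ satisfies
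$$
bI\preceq E\preceq aI\qquad\text{outside }K.
$$
Taking $g=0$ and $K=\emptyset$ shows that $1$ is attainable. We claim that if $a$ is attainable, then so is $(1-c/8)a$.

Let $\Omega$ be the compact subset of $\TT^n$ on which $bI\preceq E\preceq aI$. Each $y\in\Omega$ has a neighbourhood on which $E/4\preceq E(y)/3\preceq E/2$. So we can cover $\Omega$ by open balls $V_1,\dots,V_q$ of diameter less than $1/2$, and choose constant positive definite matrices $A_j$, such that
\begin{equation}\label{eq:freeze}
\tfrac14E\preceq A_j^2\preceq\tfrac12E\qquad\text{on }V_j.
\end{equation}
Choose smooth functions $\chi_j\geq0$, supported in $V_j$, whose sum is $1$ on $\Omega$. Identify each $V_j$ with one of its lifts to $\RR^n$. For large numbers $N_j$, define
$$
G_j(x)=N_j^{-2}\chi_j(x)\,G(N_jA_jx)\qquad(x\in V_j),
$$
and extend $G_j$ periodically, by zero outside $V_j+\ZZ^n$. Since $G$ and $\nabla G$ are bounded, on $V_j$ we have
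\begin{equation}\label{eq:hessian}
\Hess G_j(x)=\chi_j(x)\,A_j\,(\Hess G)(N_jA_jx)\,A_j+O(1/N_j).
\end{equation}
By \eqref{eq:block} and \eqref{eq:freeze}, the main term lies between $\frac c4\chi_jE$ and $\frac12\chi_jE$, except on the closed periodic set
$$
K_j=\{x\in V_j\cap\supp\chi_j: N_jA_jx\in K_0\}+\ZZ^n.
$$

The set $A_j^{-1}K_0$ is scattered, and distinct integer translates of $V_j$ are at least $1/2$ apart. So for large $N_j$ the set $K_j$ is $(D_j/N_j,s_j/N_j)$-scattered, where $D_j$ and $s_j$ do not depend on $N_j$. By Lemma~\ref{lem:union}, we can choose $N_1,\dots,N_q$ in turn so large that each union $K\cup K_1\cup\dots\cup K_j$ is scattered. We also take them so large that the norms of the error terms in \eqref{eq:hessian} sum to at most $cb/8$.

Put $K'=K\cup K_1\cup\dots\cup K_q$ and $g'=g+\sum_jG_j$. A point outside $K'$ lies in $\Omega$, where $\sum_j\chi_j=1$ and $bI\preceq E$. At such a point, therefore,
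$$
\tfrac c8E\preceq\sum_j\Hess G_j\preceq\tfrac58E.
$$
It follows that $\frac38bI\preceq I-\Hess g'\preceq(1-\frac c8)aI$ outside $K'$, which proves the claim.

Iterating, we find that some $a<\eps$ is attainable. Let $g_1$ and $K$ be the corresponding function and set, so that $U_1$ contains the complement of $K$.

\medskip
\emph{Step 3: the rooms.} Suppose that $K$ is $(D,s)$-scattered. Divide $K$ into classes, placing two points in the same class if an $s$-chain in $K$ joins them. The classes are bounded, and their open $(s/2)$-neighbourhoods are disjoint. On the neighbourhood of a class $C$, consider the function $\frac12\|x-p_C\|^2$, where $p_C$ is the centre of the smallest closed ball containing $C$. Together these form a smooth periodic function, with Hessian $I$, on a periodic open set containing $K$. Multiply it by a smooth periodic function that is supported in this open set and equals $1$ near $K$. The product $g_2$ satisfies $K\subseteq U_2$.
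\end{proof}

\begin{corollary}\label{cor:taylor}
For every $n$ and all $\eps,R>0$, there are smooth functions $g_1,g_2:\RR^n\to\RR$ with bounded gradients, and a map $i:\RR^n\to\{1,2\}$, such that $g=g_{i(y)}$ satisfies
\begin{equation}\label{eq:taylor}
\Bigl|g(x)-g(y)-\nabla g(y)\cdot(x-y)-\tfrac12\|x-y\|^2\Bigr|\leq\tfrac\eps2\|x-y\|^2
\end{equation}
whenever $\|x-y\|\leq R$.
\end{corollary}

\begin{proof}
Replace the functions of Proposition~\ref{prop:pinch} by $\Lambda^2g_i(x/\Lambda)$. They remain periodic, so their gradients are bounded, and the sets $U_i$ are dilated by $\Lambda$. By the Lebesgue number lemma, if $\Lambda$ is large then the closed ball of radius $R$ about any point $y$ lies in one of the dilated sets. Let $i(y)$ be the index of such a set, and apply Taylor's theorem.
\end{proof}

We now prove the first half of Theorem~\ref{thm:triangles}. Apply Corollary~\ref{cor:taylor} with $\eps=1/10$ and $R=2$. Let $L\geq1$ bound both gradients, and put $\delta=1/(10L)$. Let $T$ have an angle of at least $\pi-\delta$, enclosed by sides of lengths $a$ and $b$. Scaling $T$ does not change $n_r(T)$, so we may assume that $a+b=2$. Give the point $x$ the colour
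$$
\left(i(x),\ \Bigl\lfloor\frac{5g_{i(x)}(x)}{2a}\Bigr\rfloor\bmod5,\ \Bigl\lfloor\frac{5g_{i(x)}(x)}{2b}\Bigr\rfloor\bmod5\right).
$$
This uses at most $50$ colours. If $T$ is isosceles then $a=b$, and it uses at most $10$.

Suppose that $x=y+au$, $y$ and $z=y+bv$ form a monochromatic copy of $T$, where $u$ and $v$ are unit vectors. The condition on the angle gives $\|u+v\|\leq\delta$. Write $g=g_{i(y)}$ and
$$
Q=\frac{g(x)-g(y)}{a}+\frac{g(z)-g(y)}{b}.
$$
As the colours agree, each fraction is at distance less than $2/5$ from an even integer. Hence $|Q-1|>1/5$. On the other hand, \eqref{eq:taylor} and $a+b=2$ give
$$
|Q-1|\leq|\nabla g(y)\cdot(u+v)|+\eps\leq L\delta+\eps=1/5,
$$
a contradiction.

\medskip

For the second half we adapt the argument of Frankl and R\"odl \cite{FR86}, choosing coordinates so that the ratio of the sides plays no role. Given $\delta\in(0,\pi/2)$, fix $m\geq3$ with $m/(m+1)\geq\cos\delta$. Let $T$ have all angles at most $\pi-\delta$. Let $\alpha$ be its largest angle, unless that is a right angle, in which case let $\alpha$ be the second largest. Then $\pi/4\leq\alpha\leq\pi-\delta$ and $0<|\cos\alpha|\leq m/(m+1)$. We can therefore choose reals $t_1,\dots,t_m$ with
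$$
\sum_jt_j=1,\qquad\sum_jt_j^2=\frac1{|\cos\alpha|}-1,
$$
since the last quantity is at least $1/m$. Put $s_j=t_1+\dots+t_j$, and let $a,b$ be nonzero reals.

To each $2m$-element subset of $\{1,\dots,n\}$ assign the vector that has the entries
$$
as_1,\dots,as_m,\ bs_m,\dots,bs_1
$$
in those positions, in this order, and zeros elsewhere. An $r$-colouring of $\RR^n$ thus colours these subsets. If $n$ is large in terms of $m$ and $r$ alone, Ramsey's theorem gives a set of size $2m+1$ all of whose $2m$-element subsets have the same colour. Let $x,y,z$ be the vectors obtained by omitting its first, middle and last element respectively. In these $2m+1$ coordinates,
\begin{align*}
x-y&=a\,(-t_1,\dots,-t_m,\ 1,\ 0,\dots,0),\\
z-y&=b\,(0,\dots,0,\ 1,\ -t_m,\dots,-t_1).
\end{align*}
The cosine of the angle at $y$ is $\operatorname{sign}(ab)\,|\cos\alpha|$. We choose the sign of $ab$ so that this angle is $\alpha$, and we choose $|a|$ and $|b|$ so that the sides enclosing it have the same lengths as in $T$. Then $x,y,z$ form a monochromatic copy of $T$, and Theorem~\ref{thm:triangles} is proved.

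\section{Proof of Theorem~\ref{thm:general}}\label{sec:general}

For the first assertion we use a colouring of the kind introduced in \cite{EGMRSS}, with the functions of Corollary~\ref{cor:taylor} in place of $\frac12\|x\|^2$. Let $X=\{x_1,\dots,x_m\}$, and take $\lambda_1,\dots,\lambda_m$ from Lemma~\ref{lem:weights}. Apply Corollary~\ref{cor:taylor} with $R=\diam X+1$, and with $\eps$ so small that $\frac\eps2R^2\sum_j|\lambda_j|\leq\frac1{4m}$. Let $L$ bound both gradients. Colour $x$ by $i(x)$ together with the residues
$$
\Bigl\lfloor\frac{2m-1}{2}\,\lambda_j\,g_{i(x)}(x)\Bigr\rfloor\bmod(2m-1),\qquad1\leq j\leq m-1.
$$
This uses at most $2(2m-1)^{m-1}$ colours.

For any points $y_1,\dots,y_m$, the two quantities
$$
\Bigl\|\sum_j\lambda_jy_j\Bigr\|^2=-\sum_{j<k}\lambda_j\lambda_k\|y_j-y_k\|^2
\qquad\text{and}\qquad
\frac12\sum_j\lambda_j\|y_j-y_m\|^2
$$
are continuous functions of the pairwise distances. For $X$ itself they equal $0$ and $1$. So there is a $\delta\in(0,1)$ such that every $\delta$-copy of $X$ satisfies
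\begin{equation}\label{eq:near}
L\Bigl\|\sum_j\lambda_jy_j\Bigr\|+\Bigl|\frac12\sum_j\lambda_j\|y_j-y_m\|^2-1\Bigr|\leq\frac1{4m}.
\end{equation}
Suppose that such a copy is monochromatic. Write $g=g_{i(y_m)}$ and
$$
Q=\sum_{j=1}^{m-1}\lambda_j\bigl(g(y_j)-g(y_m)\bigr).
$$
By \eqref{eq:taylor} and \eqref{eq:near}, we have $|Q-1|\leq1/(2m)$. But each of the $m-1$ summands is within $2/(2m-1)$ of an even integer, so $|Q-1|\geq1/(2m-1)$. This contradiction proves the first assertion.

\medskip

With only two colours we cannot record which of $g_1,g_2$ is in use. Instead, we arrange that the choice changes at most six times along any short segment. Among $43$ collinear points, seven consecutive ones then use the same function, and for these we use a version of the two-colouring by which \cite{EGMRSS} avoids long progressions.

\begin{lemma}\label{lem:seven}
There are no reals $w_0,\dots,w_6\in[0,1]+2\ZZ$ such that
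$$
\tfrac29<w_{j-1}-2w_j+w_{j+1}<\tfrac13\qquad(1\leq j\leq5).
$$
\end{lemma}

\begin{proof}
Let $r_j\in[0,1]$ be congruent to $w_j$ modulo $2$, and put $\Delta_j=r_{j-1}-2r_j+r_{j+1}$. As $|\Delta_j|\leq2$, either $\frac29<\Delta_j<\frac13$ or $\Delta_j<-\frac53$. In the second case we may assume that $j\leq4$, by reversing the sequence if necessary. Then
$$
-3\leq2r_{j-1}-3r_j+r_{j+2}=2\Delta_j+\Delta_{j+1}<-\tfrac{10}3+\tfrac13=-3,
$$
which is absurd. So every $\Delta_j$ exceeds $\frac29$, and
$$
2\geq r_0-2r_3+r_6=\Delta_1+2\Delta_2+3\Delta_3+2\Delta_4+\Delta_5>2,
$$
which is again absurd.
\end{proof}

Take $g_1,g_2,U_1,U_2$ from Proposition~\ref{prop:pinch} with $\eps=1/10$. Choose a smooth function $\kappa:\TT^n\to[0,1]$ that is supported in $U_1$ and equals $1$ outside $U_2$. Fix $C>1+\max|g_2|$ and put $\eta=g_2+C(2\kappa^3-1)$. Where $\kappa=0$ we have $\Hess\eta=\Hess g_2$, so $\eta$ is convex there. Lemma~\ref{lem:oscillate} now provides a length $\ell$ and a periodic function
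$$
f=\eta+\kappa^3\sin(Ng_1).
$$
This function is negative where $\kappa=0$ and positive where $\kappa=1$. Therefore the closed periodic sets
$$
W_1=\{f\geq0\},\qquad W_2=\{f\leq0\}
$$
satisfy $W_i\subseteq U_i$. Choose $h>0$ so that $42h\leq\ell$ and every point within $6h$ of $W_i$ lies in $U_i$. Let $i(x)=1$ on $W_1$ and $i(x)=2$ elsewhere, and give $x$ the colour
$$
\Bigl\lfloor\frac{g_{i(x)}(x)}{4h^2}\Bigr\rfloor\bmod2.
$$

By scaling, we may assume that $X=\{0,h,\dots,42h\}$. Suppose that there are monochromatic $\delta$-copies $y_0,\dots,y_{42}$ of $X$ for a sequence of values $\delta\to0$. The colouring is periodic, so we may take $y_0\in[0,1]^n$. Pass to a subsequence on which the colour $p\in\{0,1\}$ and all the labels $i_j=i(y_j)$ are constant, and each $y_j$ converges to a point $x_j$. Then $x_j=x_0+jhv$ for a unit vector $v$, and
\begin{equation}\label{eq:limit}
x_j\in W_{i_j},\qquad\frac{g_{i_j}(x_j)}{4h^2}-p\in[0,1]+2\ZZ\qquad(0\leq j\leq42).
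\end{equation}

The sequence $i_0,\dots,i_{42}$ changes value at most six times. Otherwise $f$ is alternately nonnegative and nonpositive at eight successive points of the segment from $x_0$ to $x_{42}$. By the mean value theorem, its $k$th derivative along the segment then alternates in the same sense at $8-k$ points. For each $k\leq6$ this derivative would have a zero on the segment, contrary to Lemma~\ref{lem:oscillate}.

The labels thus form at most seven runs. Since $43>7\cdot6$, some seven consecutive points $x_j$ share a label $i$. The segment that they span lies in $U_i$, so the second differences of the numbers $g_i(x_j)/(4h^2)-p$ lie between $9/40$ and $11/40$. Together with \eqref{eq:limit}, this contradicts Lemma~\ref{lem:seven}. So for some $\delta>0$ there is no monochromatic $\delta$-copy of $X$, and Theorem~\ref{thm:general} is proved.

\begin{thebibliography}{99}

\bibitem{BB}
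I.~K. Babenko and S.~A. Bogatyi.
\newblock Mapping a sphere into Euclidean space.
\newblock \emph{Math. Notes}, 46:683--686, 1989.

\bibitem{BD}
G.~Bell and A.~Dranishnikov.
\newblock On asymptotic dimension of groups.
\newblock \emph{Algebr. Geom. Topol.}, 1:57--71, 2001.

\bibitem{BK}
B.~Bukh and R.~N. Karasev.
\newblock Suborbits in Knaster's problem.
\newblock \emph{Bull. Lond. Math. Soc.}, 46:269--278, 2014.

\bibitem{Chen}
W.~Chen.
\newblock Counterexamples to Knaster's conjecture.
\newblock \emph{Topology}, 37:401--405, 1998.

\bibitem{DK}
V.~L. Dol'nikov and R.~N. Karasev.
\newblock Dvoretzky type theorems for multivariate polynomials and sections of convex bodies.
\newblock \emph{Geom. Funct. Anal.}, 21:301--318, 2011.

\bibitem{EGMRSS}
P.~Erd\H{o}s, R.~L. Graham, P.~Montgomery, B.~L. Rothschild, J.~Spencer, and E.~G. Straus.
\newblock Euclidean Ramsey theorems. I.
\newblock \emph{J. Combin. Theory Ser. A}, 14:341--363, 1973.

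\bibitem{Floyd}
E.~E. Floyd.
\newblock Real-valued mappings of spheres.
\newblock \emph{Proc. Amer. Math. Soc.}, 6:957--959, 1955.

\bibitem{FR86}
P.~Frankl and V.~R\"odl.
\newblock All triangles are Ramsey.
\newblock \emph{Trans. Amer. Math. Soc.}, 297:777--779, 1986.

\bibitem{FR90}
P.~Frankl and V.~R\"odl.
\newblock A partition property of simplices in Euclidean space.
\newblock \emph{J. Amer. Math. Soc.}, 3:1--7, 1990.

\bibitem{HR}
A.~Hinrichs and C.~Richter.
\newblock The Knaster problem: more counterexamples.
\newblock \emph{Israel J. Math.}, 145:311--324, 2005.

\bibitem{Hopf}
H.~Hopf.
\newblock Eine Verallgemeinerung bekannter Abbildungs- und \"Uberdeckungss\"atze.
\newblock \emph{Portugal. Math.}, 4:129--139, 1944.

\bibitem{ILW}
M.-R. Ivan, I.~Leader, and M.~Walters.
\newblock Generalised prisms and Euclidean Ramsey theory.
\newblock arXiv:2606.13472, 2026.

\bibitem{KS}
B.~S. Kashin and S.~J. Szarek.
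\newblock The Knaster problem and the geometry of high-dimensional cubes.
\newblock \emph{C. R. Math. Acad. Sci. Paris}, 336:931--936, 2003.

\bibitem{Knaster}
B.~Knaster.
\newblock Probl\`eme 4.
\newblock \emph{Colloq. Math.}, 1:30--31, 1947.

\bibitem{Milman}
V.~D. Milman.
\newblock A few observations on the connections between local theory and some other fields.
\newblock In \emph{Geometric Aspects of Functional Analysis (1986/87)}, Lecture Notes in Math. 1317, pages 283--289. Springer, 1988.

\bibitem{Mirabi}
M.~Mirabi.
\newblock One-point extensions of Euclidean Ramsey sets.
\newblock arXiv:2608.11736, 2026.

\bibitem{Moore}
K.~Moore.
\newblock A pyramid with a Ramsey base is Ramsey.
\newblock arXiv:2608.09649, 2026.

\bibitem{Nash}
J.~Nash.
\newblock $C^1$ isometric imbeddings.
\newblock \emph{Ann. of Math. (2)}, 60:383--396, 1954.

\bibitem{OpenAI}
OpenAI.
\newblock A classification of finite Euclidean Ramsey configurations.
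\newblock Preprint, \url{https://github.com/openai/math}, 2026.

\bibitem{Palvolgyi}
D.~P\'alv\"olgyi.
\newblock A cyclic non-Ramsey heptagon.
\newblock arXiv:2609.23327, 2026.

\bibitem{Sibony}
N.~Sibony.
\newblock Une classe de domaines pseudoconvexes.
\newblock \emph{Duke Math. J.}, 55:299--319, 1987.

\end{thebibliography}

\end{document}
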